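\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bb}{\mathfrak{b}}

\begin{document}

\title[Diffusion over tree-like domains]{Diffusion over tree-like domains: a characterization of intrinsic ultracontractivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subsetneq\R^N$ be a domain that is Gromov hyperbolic in its quasihyperbolic metric. This class contains every simply connected proper planar domain, and in particular the ramified domains used as models of bronchial trees. We study the equation
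$$\frac{\partial u}{\partial t}-\operatorname{div}(A\nabla u)=0\qquad\text{in }(0,\infty)\times\Omega,$$
with symmetric bounded measurable coefficients, under arbitrary Dirichlet, Neumann, Robin or mixed boundary conditions. We first obtain a two-sided formula for the Green function in terms of a single stationary solution. We then determine, up to a constant factor, the time after which the heat kernel is comparable to the product of ground states. This gives a necessary and sufficient condition for intrinsic ultracontractivity, which is purely geometric for Neumann conditions. For the Dirichlet Laplacian it characterizes all intrinsically ultracontractive simply connected planar domains. If the area is finite, the condition is that $\operatorname{dist}(x,\partial\Omega)^2\,k(o,x)\to0$ as the quasihyperbolic distance $k(o,x)$ from a fixed point tends to infinity.
\end{abstract}
\maketitle

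\section{Introduction and statements of main results}\label{sec1}

\subsection{Bronchial trees and boundary regularity}

Oxygen diffuses through the last generations of a branching system of airways and is absorbed at the walls. Silva-P\'erez and V\'elez-Santiago \cite{SV} model this by a parabolic problem with mixed Dirichlet and Robin conditions on the self-similar planar tree of Achdou and Tchou \cite{AT}. They include the critical tree, whose branches touch and which is not an extension domain. Their passage from the stationary to the time-dependent problem uses ultracontractivity, that is, boundedness of the heat kernel at every positive time. For that tree, ultracontractivity follows from a Sobolev inequality.

Actual trees are three-dimensional, are not self-similar, and may have narrow passages. The Sobolev inequality can then fail, and the heat kernel may be bounded immediately, only after a waiting time, or never. Our purpose is to decide which of these occurs, and to answer the corresponding question for every law of absorption at the walls.

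\subsection{Hyperbolic domains}

Let $\Omega\subsetneq\R^N$, $N\ge2$, be a domain, and put $\delta(x):=\operatorname{dist}(x,\partial\Omega)$. The quasihyperbolic distance $k(x,y)$ is the infimum of $\int_\gamma ds/\delta$ over the curves $\gamma$ joining $x$ to $y$ in $\Omega$. The space $(\Omega,k)$ is proper and geodesic. Given a root $o\in\Omega$, write
$$k(x):=k(o,x),\qquad (x|y):=\tfrac12\big(k(x)+k(y)-k(x,y)\big).$$
We assume throughout that $\Omega$ is \textbf{Gromov hyperbolic}: there is $\kappa\ge0$ such that, for every choice of the root,
\begin{equation}\label{hyp}
(x|y)\ge\min\{(x|z),(z|y)\}-\kappa\qquad\text{for all }x,y,z\in\Omega.
\end{equation}
Metric trees satisfy \eqref{hyp} with $\kappa=0$. Simply connected planar domains satisfy it with an absolute constant. It also holds for uniform and inner uniform domains and for their quasiconformal images \cite{BHK}. We assume no boundedness, no extension property, no John condition, and no thickness of the complement.

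From now on $o$ is fixed. For each $x$ we choose, measurably, a unit speed geodesic $\gamma_x:[0,k(x)]\to\Omega$ from $o$ to $x$. We denote by $D_x$ the open Euclidean ball with center $x$ and radius $\delta(x)/2$.

\subsection{The diffusion equation}

Let $A$ be a real symmetric measurable matrix with $\alpha_0I\le A\le\alpha_0^{-1}I$. We consider the problem formally given by
\begin{equation}\label{heat}
\frac{\partial u}{\partial t}-\operatorname{div}(A\nabla u)=0\ \text{ in }(0,\infty)\times\Omega,\qquad A\nabla u\cdot\mathbf n+\beta u=0\ \text{ on }(0,\infty)\times\partial\Omega,
\end{equation}
where $0\le\beta\le\infty$. In the spirit of Arendt and Warma \cite{AW}, we describe the boundary condition by an order property.

\begin{definition}\label{bc}
A \textbf{boundary condition} consists of a linear space $\V$, with $H^1_0(\Omega)\subseteq\V\subseteq H^1(\Omega)$, and a nonnegative symmetric bilinear form $\bb$ on $\V$ vanishing on $H^1_0(\Omega)$, such that:
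\begin{enumerate}
\item[(a)] the form $\E(u,w):=\int_\Omega A\nabla u\cdot\nabla w\,dx+\bb(u,w)$, with domain $\V$, is closed in $L^2(\Omega)$;
\item[(b)] if $u\in\V$, $w\in H^1(\Omega)$ and $|w|\le|u|$, then $w\in\V$ and $\bb(w,w)\le\bb(u,u)$.
\end{enumerate}
\end{definition}

The Dirichlet and Neumann conditions are the cases $\V=H_0^1(\Omega)$ and $\V=H^1(\Omega)$, with $\bb=0$. For Robin and mixed conditions, let $\operatorname{Tr}$ be a trace map from $H^1(\Omega)$ to $\mu$-measurable functions that is continuous in measure, vanishes on $H^1_0(\Omega)$, and commutes with the modulus. Then one takes $\bb(u,u)=\int\beta\,|\operatorname{Tr}u|^2d\mu$ on the functions for which this is finite, with $\beta=\infty$ on the Dirichlet part. This covers the boundary conditions of \cite{SV}.

By (b), $\E$ is a Dirichlet form. Let $L\ge0$ be its operator and $p_t(x,y)$ its heat kernel. Following Davies and Simon \cite{DS}, $L$ is \textbf{intrinsically ultracontractive} if it has a positive eigenfunction $e_1\in L^2(\Omega)$ and, for each $t>0$, the quotient $p_t(x,y)/(e_1(x)e_1(y))$ is bounded above and away from zero. For Neumann conditions on a domain of finite volume this is ordinary ultracontractivity.

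Which domains have this property has been studied since \cite{DS}, mostly for Dirichlet conditions. Broad sufficient conditions were found by Ba\~nuelos \cite{Ban}, Davis \cite{Dav}, Bass and Burdzy \cite{BaBu}, and Aikawa \cite{Aik15}. Ba\~nuelos and Davis \cite{BD} obtained a characterization for planar domains above the graph of a function, and M\'endez-Hern\'andez \cite{MH} took further steps toward a geometric characterization. On inner uniform domains, Gyrya and Saloff-Coste \cite{GS} proved two-sided Neumann and Dirichlet heat kernel bounds. As far as we know, no necessary and sufficient condition was available for all simply connected planar domains, under either boundary condition.

\subsection{Main results}

A constant is \textbf{structural} if it depends only on $N$, $\kappa$ and $\alpha_0$. In particular it does not depend on the boundary condition. We write $X\approx Y$ if $C^{-1}X\le Y\le CX$ with $C$ structural.

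Put $q:=\delta(o)^{-2}\chi_{D_o}$ and let $G$ be the Green function of $L+q$. The term $q$ makes $G$ finite even in the Neumann case. The \textbf{stationary profile} $h:=Gq$ solves $Lh=q(1-h)$. It is the steady concentration when the root is in contact with a reservoir of concentration one. Set
\begin{equation}\label{defR}
\omega(x):=\frac{1}{h(x)^2\delta(x)^{N-2}},\qquad R(x,y):=\omega(o)+\int_0^{(x|y)}\omega(\gamma_x(s))\,ds.
\end{equation}
One may think of $R(x,y)$ as the resistance of the trunk common to $x$ and $y$. Let $\Phi(s):=\log^+(1/s)$ if $N=2$, and $\Phi(s):=(s^{2-N}-1)^+$ if $N\ge3$. Our first result is the stationary estimate on which the rest depends.

\begin{theorem}\label{T1}
For every boundary condition and all $x\ne y$ in $\Omega$,
\begin{equation}\label{green}
g(x,y):=\frac{G(x,y)}{h(x)h(y)}\approx R(x,y)+\omega(x)\,\Phi(k(x,y)).
\end{equation}
Moreover, $\min\{g(x,w),g(w,y)\}\le Cg(x,y)$ for all $x,y,w\in\Omega$, with $C$ structural.
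\end{theorem}

Theorem \ref{T1} comes from a boundary Harnack principle, Proposition \ref{BHP}. For Dirichlet conditions such principles are due to Ancona \cite{Anc87}, whose theory requires a Hardy inequality, and to Aikawa \cite{Aik01} on uniform domains. For Robin conditions, David, Decio, Engelstein, Filoche, Mayboroda and Michetti \cite{DDEFMM} treat bounded uniform domains with a doubling boundary measure of dimension greater than $N-2$. In our setting a Sobolev function cannot be localized by multiplying it by a cut-off function. We use instead a version of the Whitney blending technique of Eriksson-Bique \cite{EB}, and we conclude with the iteration of De Silva and Savin \cite{DSS}.

We turn to problem \eqref{heat}. Define the \textbf{waiting time}
$$T^*:=\inf\Big\{t>0:\ \frac{p_t(x,y)}{h(x)h(y)}\ \text{ is bounded above and away from zero}\Big\}\in[0,\infty].$$
By Lemma \ref{basic} below, $T^*=0$ if and only if $L$ is intrinsically ultracontractive. Put $d\nu:=h^2dx$. The \textbf{shadow} of $z\in\Omega$, which is the part of the domain lying behind $z$, and its mass are
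$$S(z):=\{x\in\Omega:(x|z)\ge k(z)-3\kappa-1\},\qquad m(z):=\nu(S(z)).$$
When $\nu(\Omega)<\infty$ we define
\begin{align}
T_1&:=\lim_{s\to\infty}\ \sup_{k(x)>s}\ \int_s^{k(x)}\omega(\gamma_x(\sigma))\,m(\gamma_x(\sigma))\,d\sigma,\label{defT1}\\
T_2&:=\limsup_{k(z)\to\infty}\ \frac{\log(1/m(z))}{m(z)}\int_{S(z)}\int_{S(z)}R(x,y)\,d\nu(x)\,d\nu(y).\label{defT2}
\end{align}
Informally, $T_1$ is the time needed to climb out of a remote branch, and $T_2$ is the time needed to drain a remote branch down to its equilibrium mass. The following is the main result of the paper.

\begin{theorem}\label{T2}
Let $\Omega$ be Gromov hyperbolic and let the boundary condition be arbitrary. If $\nu(\Omega)=\infty$, then $T^*=\infty$. If $\nu(\Omega)<\infty$, then
\begin{equation}\label{main}
T^*\approx T_1+T_2.
\end{equation}
In particular, $L$ is intrinsically ultracontractive if and only if $\nu(\Omega)<\infty$ and $T_1=T_2=0$. In that case $p_t(x,y)/(h(x)h(y))$ extends continuously to $(0,\infty)\times X\times X$, where $X$ is the Gromov compactification of $\Omega$.
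\end{theorem}

The difficult half of \eqref{main} is the upper bound. The usual route to ultracontractivity integrates the worst local time scale over all depths. This loses too much, because the worst branch may change with the depth. We use instead the estimate of Frazier, Nazarov and Verbitsky \cite{FNV} for quasi-metric kernels, which Theorem \ref{T1} makes available. The shape of \eqref{main}, and the reduction to escape from small sets, follow Hermon and Peres \cite{HP}. They showed that on a finite weighted tree the $L^2$ mixing time is comparable to the larger of the $L^1$ mixing time and the inverse log-Sobolev constant. For Neumann conditions in simply connected planar domains, sums like \eqref{defT1} were used by Burdzy, Chen and Marshall \cite{BCM} to study expected hitting times.

In the classical cases the profile can be eliminated.

\begin{theorem}\label{T3}
Let $\Omega$ be Gromov hyperbolic.
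\begin{enumerate}
\item[(a)] Suppose $|\Omega|<\infty$. The Neumann heat kernel is bounded for every $t>0$ if and only if \eqref{defT1} and \eqref{defT2} vanish for $\omega=\delta^{2-N}$ and $d\nu=dx$. In particular, this property does not depend on $A$.
\item[(b)] Let $\Omega\subsetneq\mathbb C$ be any simply connected domain, $\varphi:\mathbb D\to\Omega$ a conformal bijection with $\varphi(0)=o$, and $L$ the Dirichlet Laplacian. Then $T^*\approx I_1+I_2$ with absolute constants, where
\begin{align*}
I_1&:=\lim_{r\to1}\ \sup_{|\zeta|=1}\int_{r<|w|<1}\frac{(1-|w|)^2}{|\zeta-w|^2}\,|\varphi'(w)|^2\,dw,\\
I_2&:=\limsup_{k(x)\to\infty}\ \delta(x)^2k(x),
\end{align*}
and $dw$ is area measure. Thus $L$ is intrinsically ultracontractive if and only if $I_1=I_2=0$. If $\Omega$ has finite area, this holds if and only if $I_2=0$.
\item[(c)] If $N=2$ and $\int_\Omega k(x)^2dx<\infty$, then $L$ is intrinsically ultracontractive for every $A$ and every boundary condition.
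\end{enumerate}
\end{theorem}

Integrals like $I_1$ measure expected lifetimes of conditioned Brownian motion \cite{BC}. The condition $I_2=0$ should be compared with the sufficient condition $k\le C\delta^{-\alpha}+C$, $\alpha<2$, of \cite{Ban}. Conditions of both kinds are thus familiar. The point of (b) is that together they suffice on every simply connected domain.

\begin{remark}
\begin{enumerate}
\item[(a)] Part (c) applies to the ramified domains of \cite{AT,SV} for every ratio $\tau\in[1/2,\tau^*]$, where $\tau^*\simeq0.5935$. They are simply connected. By self-similarity, the integral of $k^2$ over each of the $2^j$ hexagons of generation $j$ is $O((j+1)^2\tau^{2j})$, and $2\tau^2<1$.
\item[(b)] Unlike \cite{SV}, we assume that $A$ is symmetric and that there is no drift. Outside the cases in Theorem \ref{T3}, our criterion requires knowledge of $h$ up to a constant factor. No result of \cite{SV} is used below.
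\end{enumerate}
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec2} sets up the energy space and lists the analytic results that we quote. Section \ref{sec3} contains the geometry and the blending construction. Theorem \ref{T1} is proved in Section \ref{sec4}, and Theorems \ref{T2} and \ref{T3} in Section \ref{sec5}.

\section{Basic preliminaries}\label{sec2}

The letters $c,C$ denote structural constants, and a subscript $a$ or $\ell$ indicates a further dependence on that parameter. The letter $M$ denotes finite constants that may depend on all the data.

\subsection{Function spaces}

We write $B_k(z,\ell)$ for quasihyperbolic balls and $v_z$ for the mean of $v$ over $D_z$. Recall that $k(x,y)$ dominates both $|\log(\delta(x)/\delta(y))|$ and $\log(1+|x-y|/\delta(x))$, and that $k(x,y)\le2|x-y|/\delta(x)<1$ for $y\in D_x$. Hence $B_k(z,\ell)$ contains at most $C_\ell$ points of a set that is $1$-separated for $k$. Chaining the balls $D_y$ along geodesics gives
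\begin{equation}\label{poinc}
\int_{B_k(z,\ell)}|v-v_z|^2dx\le C_\ell\,\delta(z)^2\int_{B_k(z,\ell+1)}|\nabla v|^2dx,\qquad v\in H^1_{loc}(\Omega).
\end{equation}

Put $\E_o(u,w):=\E(u,w)+\int quw\,dx$. By \eqref{poinc}, $\E_o$ controls the $H^1$ norm on compact subsets of $\Omega$, so it is a transient Dirichlet form. The completion $\F$ of $\V$ for $\E_o$ is its extended Dirichlet space, and is a subspace of $H^1_{loc}(\Omega)$. The forms $\E$ and $\bb$ extend to $\F$ by continuity. If $f$ is bounded with compact support in $\Omega$, then $Gf\in\F$ and $\E_o(Gf,w)=\int fw\,dx$ for all $w\in\F$ (see \cite[Section 1.5]{FOT}).

\begin{lemma}\label{lattice}
\begin{enumerate}
\item[(a)] If $u\in\F$, $w\in H^1_{loc}(\Omega)$, $\nabla w\in L^2$ and $|w|\le|u|$, then $w\in\F$ and $\bb(w,w)\le\bb(u,u)$.
\item[(b)] If $u,w\in\F$ and $uw\ge0$, then $\bb(u,w)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
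Take $u_n\in\V$ converging to $u$ in $\F$. The functions $w_n:=\max\{-|u_n|,\min\{w,|u_n|\}\}$ lie in $\V$ and satisfy $\bb(w_n,w_n)\le\bb(u_n,u_n)$. They are bounded in $\F$ and converge to $w$ in $L^2_{loc}$, hence weakly in $\F$. This gives (a). Part (b) follows from (a), since $|u-w|\le|u+w|$.
\end{proof}

\begin{definition}
A function $u\in\F$ is a \textbf{solution in} an open set $U\subseteq\Omega$ if $\E(u,w)=0$ for every $w\in\F$ that vanishes a.e.\ outside $U$.
\end{definition}

This includes the boundary condition wherever $U$ reaches the boundary. For example, $Gf$ is a solution in any open set that misses $D_o\cup\operatorname{supp}f$.

\subsection{Known analytical results}

We use the interior De Giorgi--Nash--Moser theory freely. Solutions are continuous in $U$, subsolutions are locally bounded by their $L^2$ means, and nonnegative solutions satisfy Harnack's inequality. Since $q\le C\delta^{-2}$, the same holds for $-\operatorname{div}A\nabla+q$ with structural constants. The heat kernels of $L$ and $L+q$ are positive and continuous on $(0,\infty)\times\Omega\times\Omega$, and $G$ is symmetric and continuous off the diagonal.

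\begin{lemma}[see \cite{Sta}]\label{interior}
Let $G_z$ be the Dirichlet Green function of $-\operatorname{div}A\nabla+q$ on the ball $\frac32D_z$. Then
$$G_z(x,y)\approx\delta(z)^{2-N}\big(1+\Phi(|x-y|/\delta(z))\big),\qquad x,y\in\tfrac43D_z.$$
On $\frac32D_z\times\frac32D_z$, the difference $G-G_z$ is a nonnegative weak solution in each variable.
\end{lemma}

\begin{lemma}[see {\cite[Chapter V, Lemma 3.1]{Gia}}]\label{iter}
Let $E\ge0$ be bounded on $[\sigma_0,\sigma_1]$, and let $0\le\vartheta<1$ and $b>0$. If $E(\sigma')\le\vartheta E(\sigma)+K(\sigma-\sigma')^{-b}$ whenever $\sigma_0\le\sigma'<\sigma\le\sigma_1$, then $E(\sigma_0)\le C(\vartheta,b)K(\sigma_1-\sigma_0)^{-b}$.
\end{lemma}

\begin{lemma}[see {\cite[Theorem 1.1]{FNV}}]\label{fnv}
Let $K:Y\times Y\to(0,\infty]$ be a symmetric kernel on a $\sigma$-finite measure space, such that $1/K(x,y)\le Q\,(1/K(x,w)+1/K(w,y))$ for all $x,y,w$. Let $\mathcal T$ be its integral operator and $K_j$ the kernel of $\mathcal T^j$. If $\|\mathcal T\|_{L^2\to L^2}<1$, then
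$$\sum_{j\ge1}K_j(x,y)\le K(x,y)\exp\big(C(Q,\|\mathcal T\|)\,K_2(x,y)/K(x,y)\big).$$
\end{lemma}

Under these hypotheses $K_2/K\le2Q\sup\mathcal T1$. Integrating in $y$, we obtain
\begin{equation}\label{fnv2}
\sum_{j\ge0}\mathcal T^j1\le\exp\big(C(Q)\sup\mathcal T1\big)\qquad\text{if }\|\mathcal T\|_{L^2\to L^2}=\tfrac12.
\end{equation}

\section{Hyperbolic domains: visual metric and cut-off functions}\label{sec3}

\subsection{The visual metric}

We denote by $[x,y]$ any quasihyperbolic geodesic from $x$ to $y$. For $\varepsilon>0$ put
$$\rho(x):=e^{-\varepsilon k(x)},\qquad d(x,y):=\varepsilon\inf_\gamma\int_\gamma\frac{\rho\,ds}{\delta},$$
where $\gamma$ joins $x$ to $y$ in $\Omega$. We need the following known facts.

\begin{theorem}[see \cite{BHK,BB}]\label{geom}
There is a structural $\varepsilon\in(0,\log2]$, fixed from now on, such that for all $x,y\in\Omega$:
\begin{enumerate}
\item[(a)] $d(x,y)\approx e^{-\varepsilon(x|y)}\min\{1,k(x,y)\}$;
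\item[(b)] $[x,y]$ contains a point $w$ with $k(w)\le(x|y)+C$;
\item[(c)] (Gehring--Hayman inequality) every curve joining $x$ to $y$ in $\Omega$ has Euclidean length at least $c$ times that of $[x,y]$;
\item[(d)] (ball separation) for each $w\in[x,y]$, every such curve passes within Euclidean distance $C\delta(w)$ of $w$.
\end{enumerate}
The completion $X$ of $(\Omega,d)$ is the Gromov compactification of $\Omega$.
\end{theorem}

From now on $B(x,r)$ denotes an open ball of $(\Omega,d)$. The function $\rho$ is $1$-Lipschitz for $d$, and every $1$-Lipschitz function has Euclidean gradient at most $\rho/\delta$. Also $d(o,x)<1$ and $d(x,y)\le(e^{\varepsilon k(x,y)}-1)\rho(x)$. In particular $D_x\subseteq B(x,\rho(x))$, and $\rho>\rho(x)/2$ on $D_x$.

For $\rho(x)\le r\le1$, let $x_r$ be the point of $\gamma_x$ at which $\rho=r$. For $r<\rho(x)$, let $x_r:=x$. In both cases $d(x,x_r)<r$. Since $e^{-\varepsilon(x|y)}=\sqrt{\rho(x)\rho(y)}\,e^{\varepsilon k(x,y)/2}$, and since $(x|w)\ge(x|y)$ for $w\in[x,y]$, Theorem \ref{geom}(a) gives
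\begin{equation}\label{kd}
k(x,y)\le C+C\log^+\frac{d(x,y)}{\min\{\rho(x),\rho(y)\}},\qquad d(x,w)\le Cd(x,y)\ \text{ for }w\in[x,y],
\end{equation}
and
\begin{equation}\label{dk}
e^{-\varepsilon(x|y)}\approx\rho(x)+d(x,y),\qquad\min\{1,k(x,y)\}\approx\min\{1,d(x,y)/\rho(x)\}.
\end{equation}

\subsection{Cut-off functions and blending}

A visual ball may contain arbitrarily large chambers. The next lemma says that it can nevertheless be cut off at the cost of one Euclidean ball.

\begin{lemma}\label{cutoff}
For each $z\in\Omega$ there is a locally Lipschitz function $\psi_z:\Omega\to[0,1]$, equal to $1$ on $B(z,3\rho(z))$ and to $0$ outside $B(z,4\rho(z))$, with $\int_\Omega|\nabla\psi_z|^2dx\le C\delta(z)^{N-2}$.
\end{lemma}

\begin{proof}
Put $r:=\rho(z)$. A rectifiable curve from $B(z,3r)$ to the complement of $B(z,4r)$ has a subcurve whose endpoints $x,y$ satisfy $d(z,x)=3r$ and $d(z,y)=4r$. Then $r\le d(x,y)\le7r$. By \eqref{kd}, $[x,y]\subseteq B(z,Cr)$. So $\rho\le Cr$ on $[x,y]$, and therefore $k(x,y)\ge c$.

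The point $w$ of Theorem \ref{geom}(b) satisfies $\rho(w)\ge c\,d(x,y)\ge cr$. Hence $k(w,z)\le C$ by \eqref{kd}. Since $k(x,y)\ge c$, the Euclidean length of $[x,y]$ is at least $c\delta(w)\ge c\delta(z)$. By Theorem \ref{geom}(c,d), the subcurve has length at least $c\delta(z)$ and passes within Euclidean distance $C\delta(z)$ of $z$.

Consequently, for a large structural $C_0$, the function $f:=C_0\delta(z)^{-1}\chi_{\{|\cdot-z|\le C_0\delta(z)\}}$ has integral at least $1$ along every such curve. Let $\psi_z(x):=(1-\inf_\gamma\int_\gamma f\,ds)^+$, where $\gamma$ joins $B(z,3r)$ to $x$ in $\Omega$. Then $|\nabla\psi_z|\le f$ a.e., and the lemma follows.
\end{proof}

We cannot estimate $\int v^2|\nabla\psi_z|^2$ for a general $v$. The following construction, modeled on \cite{EB}, multiplies the functions $\psi_z$ only by constants.

\begin{lemma}\label{blend}
There is a structural $C_1\ge24$ with the following property. Let $\zeta:\Omega\to\R$ be $1$-Lipschitz for $d$, with $\zeta(o)\le1$. Let $s>0$, and let $0\le v\in H^1_{loc}(\Omega)$ vanish on $\{\rho\ge s\}$. Then there is $w\in H^1_{loc}(\Omega)$ with $0\le w\le v$, $w=v$ on $\{\zeta\le0\}$, $w=0$ on $\{\zeta\ge C_1s\}$, and
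$$\int_{\{\zeta>0\}}|\nabla w|^2dx\le C\int_{\{|\zeta|<C_1s\}}|\nabla v|^2dx.$$
\end{lemma}

\begin{proof}
Let $Z$ be a maximal subset of $\{8\rho=\zeta\}$ that is $1$-separated for $k$. If $8\rho(x)\le\zeta(x)$, then $\gamma_x$ meets $\{8\rho=\zeta\}$ at some point $x'$, and some $z\in Z$ has $k(z,x')<1$. Thus $d(x,z)<\rho(x')+\rho(z)\le3\rho(z)$. So the balls $B_z:=B(z,3\rho(z))$, $z\in Z$, cover $\{8\rho\le\zeta\}$.

On $B(z,4\rho(z))$ we have $4\rho(z)\le\zeta\le12\rho(z)$. Call $z,z'\in Z$ neighbors if these larger balls meet. By \eqref{kd}, neighbors satisfy $k(z,z')\le C$, so each $z$ has at most $C$ neighbors. The larger balls form a locally finite family in $\Omega$, because $\rho\le5\rho(z)$ on $B(z,4\rho(z))$. Define
$$\bar v:=\frac{\sum_{z\in Z}v_z\psi_z}{\max\{1,\sum_{z\in Z}\psi_z\}},\qquad\eta:=\min\Big\{1,\Big(\frac{\zeta}{8\rho}-1\Big)^+\Big\},\qquad\tilde w:=(1-\eta)v+\eta\bar v.$$
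Then $\tilde w\ge0$, and $\tilde w=v$ on $\{\zeta\le0\}$. The function $(1-\eta)v$ vanishes unless $\zeta<16\rho<16s$. If $\zeta(x)\ge24s$ and $\psi_z(x)\ne0$, then $\rho(z)\ge2s$, and so $v_z=0$. Hence $\tilde w=0$ on $\{\zeta\ge24s\}$.

We estimate
$$\nabla\tilde w=(1-\eta)\nabla v+\eta\nabla\bar v+(\bar v-v)\nabla\eta$$
on $\{\zeta>0\}$. The first term obeys the required bound. The other two vanish a.e.\ outside $\bigcup B_z$. Let $E_z:=\int_{B_k(z,\ell)}|\nabla v|^2dx$, with $\ell$ a large structural constant. By \eqref{poinc}, $|v_z-v_{z'}|^2\le C\delta(z)^{2-N}E_z$ for neighbors. On $B_z$ we have $\sum\psi_{z'}\ge1$, so
$$|\bar v-v_z|\le\max_{z'}|v_{z'}-v_z|,\qquad|\nabla\bar v|\le2\max_{z'}|v_{z'}-v_z|\sum_{z'}|\nabla\psi_{z'}|,$$
where $z'$ runs over the neighbors of $z$. Lemma \ref{cutoff} now gives $\int_{B_z}|\nabla\bar v|^2\le CE_z$.

Next, $|\nabla\eta|\le C/\delta$. At almost every point of $B_z$ where $\nabla\eta\ne0$ we have $\rho>\zeta/16\ge\rho(z)/4$, so the point lies in $B_k(z,C)$. Thus \eqref{poinc} gives $\int_{B_z}|\bar v-v|^2|\nabla\eta|^2\le CE_z$.

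Finally, $E_z=0$ unless $\rho(z)\le Cs$, and in that case $B_k(z,\ell)\subseteq\{|\zeta|<C_1s\}$ if $C_1$ is large. These balls have bounded overlap. Therefore $\tilde w$ satisfies the energy bound, and $w:=\min\{v,\tilde w\}$ has all the required properties.
\end{proof}

\section{The elliptic problem}\label{sec4}

\subsection{The stationary profile}

\begin{lemma}\label{profile}
\begin{enumerate}
\item[(a)] We have $0<h\le1$ and $h\ge c$ on $D_o$. If $k(x,y)\le1$, then $h(x)\approx h(y)$.
\item[(b)] If $f\ge0$ is bounded with compact support in $\Omega$, then $Gf\le Mh$.
\item[(c)] If $0\le F\in H^1_{loc}(\Omega)$ is bounded and $h\nabla F\in L^2$, then $hF\in\F$ and
\begin{equation}\label{gs}
\E_o(hF,hF)=\int_\Omega h^2A\nabla F\cdot\nabla F\,dx+\int_\Omega qhF^2dx.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Testing the equation for $h$ with $w=(h-1)^+$ and using Lemma \ref{lattice} gives $\int A\nabla w\cdot\nabla w+\int qw^2\le0$. So $h\le1$. By Lemma \ref{interior}, $h\ge c$ on $\frac43D_o$. Harnack's inequality outside $\overline{D_o}$ completes (a).

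For (b), choose $M$ with $Gf\le Mh$ on $\operatorname{supp}f$, and put $w:=(Gf-Mh)^+$. Then $\E_o(w,w)=\E_o(Gf-Mh,w)=-M\int qw\le0$.

In (c), Lemma \ref{lattice}(a) shows that $h\,\chi(F)\in\F$ for every locally Lipschitz $\chi$. Given $\eta>0$, take a Lipschitz partition of unity $\{\chi_i\}$ on $\R$ with $\chi_i$ supported in $[(i-1)\eta,(i+1)\eta]$, and put $w_i:=hF\chi_i(F)$. By Lemma \ref{lattice}(b), both $\bb(hF,w_i)$ and $\bb(h,Fw_i)$ differ from $i\eta\,\bb(h,w_i)$ by at most $\eta\,\bb(h,w_i)$. Summing over $i$ and letting $\eta\to0$, we get $\bb(hF,hF)=\bb(h,hF^2)$. Hence
$$\E_o(hF,hF)-\E_o(h,hF^2)=\int_\Omega h^2A\nabla F\cdot\nabla F\,dx.$$
Since $\E_o(h,hF^2)=\int qhF^2$, this is \eqref{gs}.
\end{proof}

\subsection{Local estimates up to the boundary}

\begin{lemma}\label{cacc}
There are structural constants $\vartheta<1$ and $C_2$ with the following property. Let $u$ be a solution in $B:=B(x_0,r)$, let $\lambda\ge0$, and put $v:=(u-\lambda)^+$. Let $E(\sigma):=\int_{B(x_0,\sigma)}|\nabla v|^2dx$, with $E(\sigma)=0$ for $\sigma\le0$. Then, for $\sigma\le r$ and $s>0$,
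\begin{equation}\label{hole}
E(\sigma-C_2s)\le\vartheta E(\sigma)+J(s),\qquad J(s):=\int_{B\cap\{\rho\ge s\}}\Big(\frac{\rho v}{s\delta}\Big)^2dx.
\end{equation}
\end{lemma}

\begin{proof}
Let $C_2:=4C_1$. We may assume $\sigma>C_2s$. Put $\zeta:=d(x_0,\cdot)-\sigma+2C_1s$ and $v':=v\min\{1,(2-\rho/s)^+\}$. Let $w'$ be given by Lemma \ref{blend} for $v'$, with $2s$ in place of $s$, and set
$$w:=w'+(v-v')\min\{1,(1-\zeta/s)^+\}.$$
Then $0\le w\le v$, $w=v$ on $\{\zeta\le0\}$, and $w=0$ outside $B(x_0,\sigma)$. Since $v-v'$ vanishes on $\{\rho\le s\}$,
$$\int_{\{\zeta>0\}}|\nabla w|^2dx\le C\big(E(\sigma)-E(\sigma-C_2s)+J(s)\big)<\infty.$$
By Lemma \ref{lattice}, $w\in\F$ and $\bb(u,w)\ge0$. Thus $\int A\nabla v\cdot\nabla w=\int A\nabla u\cdot\nabla w\le0$, which gives
$$E(\sigma-C_2s)\le C\big(E(\sigma)-E(\sigma-C_2s)+J(s)\big).$$
Add $CE(\sigma-C_2s)$ to both sides and divide by $C+1$.
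\end{proof}

The next estimate replaces Moser iteration. It shows that a solution which grows at most like a power of $1/\rho$ is bounded.

\begin{lemma}\label{key}
Let $a>0$ and $\rho(x_0)\le r\le1$. If $u$ is a solution in $B(x_0,r)$, then
$$\sup_{B(x_0,r/2)}u\le C_a\sup_{B(x_0,r)}(\rho/r)^au^+.$$
\end{lemma}

\begin{proof}
Let $K$ be the supremum on the right, which we may assume finite, and let $z:=(x_0)_r$. By \eqref{kd},
\begin{equation}\label{top}
B(x_0,r)\cap\{\rho\ge s\}\subseteq B_k\big(z,C+C\log(r/s)\big),\qquad0<s\le r.
\end{equation}
Hence, for $\lambda=0$, we have $J(s)\le C_aK^2\delta(z)^{N-2}(r/s)^b$, where $b$ depends only on $a$ and the structural constants. Lemmas \ref{cacc} and \ref{iter} yield
\begin{equation}\label{energy}
\int_{B(x_0,3r/4)}|\nabla u^+|^2dx\le C_aK^2\delta(z)^{N-2}.
\end{equation}

For $j\ge2$ put $s_j:=4^{-j}r$, $r_j:=r/2+2^{-j}r$, and
$$\lambda_j:=\max_{2\le i\le j}\ \sup\{u^+(x):x\in B(x_0,r_i),\ \rho(x)\ge s_i\},\qquad v_j:=(u-\lambda_j)^+.$$
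In Lemma \ref{cacc}, applied on $B(x_0,r_j)$ with $\lambda=\lambda_j$ and $s=s_j$, the term $J$ vanishes. Iterating \eqref{hole} $\lfloor2^j/(4C_2)\rfloor$ times and using \eqref{energy}, we obtain
\begin{equation}\label{decay}
\int_{B_j}|\nabla v_j|^2dx\le C_ae^{-c2^j}K^2\delta(z)^{N-2},\qquad B_j:=B(x_0,r_j-2^{-j-2}r).
\end{equation}

Let $x\in B(x_0,r_{j+1})$ with $s_{j+1}\le\rho(x)<s_j$, and put $x':=x_{2s_j}$. Then $D_x\subseteq B_k(x',\ell)$ for a structural $\ell$. If $j$ is at least a structural $j_0$, then $B_k(x',\ell+1)\subseteq B(x,Cs_j)\subseteq B_j$, and $v_j$ vanishes on $D_{x'}$. The interior estimate for subsolutions, together with \eqref{poinc}, \eqref{top} and \eqref{decay}, gives
$$v_j(x)^2\le C\delta(x)^{2-N}\int_{B_j}|\nabla v_j|^2dx\le C_aC^je^{-c2^j}K^2.$$
Thus $\sum_{j\ge j_0}(\lambda_{j+1}-\lambda_j)\le C_aK$. Also $\lambda_{j_0}\le C_aK$. Since $u\le\sup_j\lambda_j$ on $B(x_0,r/2)$, the proof is complete.
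\end{proof}

\subsection{Comparison and oscillation}

\begin{prop}\label{BHP}
There is a structural $\Lambda\ge4$ with the following property. Let $\rho(x_0)\le r\le1/4$ and $z:=(x_0)_r$. If $u_1,u_2$ are solutions in $B(x_0,\Lambda r)$ and are nonnegative there, then
$$u_1(x)\le Cu_1(z)\quad\text{and}\quad u_1(x)u_2(z)\le Cu_1(z)u_2(x)\qquad\text{for all }x\in B(x_0,r).$$
\end{prop}

\begin{proof}
Write $B_\sigma:=B(x_0,\sigma)$. If $\Lambda$ is large, \eqref{kd} and Harnack's inequality along $[x,z]$ give
\begin{equation}\label{chain}
c\,(\rho/r)^au_i(z)\le u_i\le C(r/\rho)^au_i(z)\qquad\text{on }B_{2r},
\end{equation}
where $a$ is a large structural exponent. The first assertion follows from Lemma \ref{key}.

For the second, \eqref{chain} allows us to assume $u_1(z)=u_2(z)=1$. It suffices to treat $x=x_0$. Indeed, for another $x\in B_r$ one applies that case with center $x$ and radius $2r$, enlarging $\Lambda$, and uses \eqref{chain} to compare the values at $x_{2r}$ and $z$.

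We follow \cite{DSS}. Fix a large $K$, and say that a solution $w$ has property $P(\sigma)$ if, for some $\eta>0$,
$$w\ge-\eta\ \text{ on }B_\sigma\qquad\text{and}\qquad w\ge K\eta\ \text{ on }B_\sigma\cap\{\rho\ge\sigma/4\}.$$
We claim that $P(\sigma)$ implies $P(\sigma/4)$ when $\sigma\le r$ and $\rho(x_0)<\sigma/4$.

Let $x\in B_{\sigma/2}$ with $\rho(x)<\sigma/4$. The balls $D_y$, for $y$ on $\gamma_x$ between $x_{\sigma/4}$ and $x$, lie in $B_\sigma$. The interior Harnack inequality for $w+\eta$ gives
\begin{equation}\label{push}
w(x)+\eta\ge c\,(\rho(x)/\sigma)^aK\eta.
\end{equation}
This also holds at the other points of $B_{\sigma/2}$, by $P(\sigma)$. At the points of $B_{\sigma/2}$ where $w<0$, it forces $(\rho/\sigma)^a\le1/(cK)$. Lemma \ref{key}, applied to $-w$, then gives $w\ge-C\eta/K$ on $B_{\sigma/4}$. On $B_{\sigma/4}\cap\{\rho\ge\sigma/16\}$, \eqref{push} gives $w\ge(c16^{-a}K-1)\eta$. So $P(\sigma/4)$ holds with $C\eta/K$ in place of $\eta$, provided $K$ is a large enough structural constant. This proves the claim.

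By the first assertion and \eqref{chain}, $w:=K'u_2-u_1$ has property $P(r)$ for a structural $K'$. Iterating the claim until $\rho(x_0)\ge\sigma/4$, we get $w(x_0)>0$.
\end{proof}

We record two consequences. First, for each $\ell\ge1$,
\begin{equation}\label{carl}
h\le C_\ell\,h(z)\qquad\text{on }B(z,\ell\rho(z)).
\end{equation}
If $(\Lambda\ell+1)\rho(z)\le1/2$, then $B(z,\Lambda\ell\rho(z))$ misses $D_o$, and \eqref{carl} follows from Proposition \ref{BHP} and Lemma \ref{profile}(a). Otherwise $k(z)\le C_\ell$, and $h\le1\le C_\ell h(z)$.

Second, let $u$ be a solution in $B(x_0,\Lambda r)$, where $\rho(x_0)\le r\le1/(4\Lambda)$, and suppose that $u/h$ is bounded on this ball. Apply Proposition \ref{BHP} to $u-(\inf u/h)h$ and $h$, in both orders. This gives the oscillation estimate
\begin{equation}\label{osc}
\operatorname*{osc}_{B(x_0,r)}\frac uh\le(1-c)\operatorname*{osc}_{B(x_0,\Lambda r)}\frac uh.
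\end{equation}

\subsection{Proof of Theorem \ref{T1}}

By Lemma \ref{profile}(a), $\omega$ changes by a bounded factor over bounded $k$-distances. By \eqref{hyp}, $k(\gamma_x(s),\gamma_y(s))\le4\kappa$ for $s\le(x|y)$. Hence
\begin{equation}\label{Rprop}
R(x,y)\approx R(y,x)\approx R(z,z)\ge c\,\omega(z),\qquad z=\gamma_x((x|y)),
\end{equation}
and $R(x,y)$ changes by a bounded factor when $x$ or $y$ is moved a bounded $k$-distance.

\smallskip
\noindent$\bullet$ \textit{Step 1. The mean of $G$ over $D_z\times D_z$.} Fix $z\in\Omega$. Put $f:=\chi_{D_z}/\int_{D_z}h$ and $\Gamma:=\int fGf=\E_o(Gf,Gf)$. We show that $\Gamma\approx R(z,z)$. Let $z_j:=\gamma_z(j)$ for the integers $0\le j\le k(z)$, so that $R(z,z)\approx\sum_j\omega(z_j)$.

By Lemma \ref{profile}(b), $F:=Gf/h$ is bounded. So $h\nabla F=\nabla Gf-F\nabla h\in L^2$, and \eqref{gs} applies. The mean $F_z$ is comparable to $\Gamma$. Telescoping the means of $F$ along $\gamma_z$ with \eqref{poinc}, we get
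\begin{align*}
c\,\Gamma&\le\Big(\omega(o)\int qhF^2\Big)^{1/2}+\sum_j\Big(\omega(z_j)\int_{B_k(z_j,3)}h^2|\nabla F|^2\Big)^{1/2}\\
&\le CR(z,z)^{1/2}\,\Gamma^{1/2}.
\end{align*}
Thus $\Gamma\le CR(z,z)$.

For the reverse inequality take $F:=\sum_j\omega(z_j)\psi_{z_j}$. Then $F\approx R(z,z)$ on $D_z$. Only the terms with $j\le C$ are nonzero on $D_o$, so $F\le C\omega(o)$ there. The gradients $\nabla\psi_{z_j}$ are supported in the sets $\{2\rho(z_j)\le d(z,\cdot)\le5\rho(z_j)\}$, which have bounded overlap. By \eqref{carl} and Lemma \ref{cutoff}, $\int h^2|\nabla\psi_{z_j}|^2\le C/\omega(z_j)$. So \eqref{gs} gives $\E_o(hF,hF)\le CR(z,z)$, and
$$c\,R(z,z)\le\int fhF=\E_o(Gf,hF)\le C\,\Gamma^{1/2}R(z,z)^{1/2}.$$
We have shown that the mean of $G$ over $D_z\times D_z$ is comparable to $h(z)^2R(z,z)$.

\smallskip
\noindent$\bullet$ \textit{Step 2. Nearby points.} By Lemma \ref{interior} and Harnack's inequality, $G-G_x$ is comparable to a nonnegative constant on $D_x\times D_x$. Together with Step 1, this proves \eqref{green} for $y\in D_x$.

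Suppose next that $1/\ell\le k(x,y)\le\ell$, where $\ell\ge3$. Move $y$ along $[x,y]$ to the point at $k$-distance $1/\ell$ from $x$, which lies in $D_x$. Harnack's inequality shows that $g(x,y)$ is comparable to $R(x,x)$, with constants depending on $\ell$.

\smallskip
\noindent$\bullet$ \textit{Step 3. Distant points.} Let $y\notin D_x$. Then $k(x,y)\ge\log(3/2)$, so the last term of \eqref{green} is at most $CR(x,y)$. Put $z:=\gamma_x((x|y))$ and $r:=d(x,y)/(8\Lambda)$. By Theorem \ref{geom}(a), $r\approx\rho(z)$.

If $\rho(x)<r$, the ball $B(x,\Lambda r)$ misses $D_o$ and a neighborhood of $y$. Apply Proposition \ref{BHP} to $h$ and $Gf_n$, where $f_n\ge0$ approximates the point mass at $y$. In the limit, $g(x,y)\approx g(x_r,y)$. This is trivial if $\rho(x)\ge r$. The same argument in the other variable gives $g(x,y)\approx g(x_r,y_r)$.

By \eqref{kd}, both $x_r$ and $y_r$ lie in $B_k(z,C)$. Also $k(x_r,y_r)\ge c$, because $d(x_r,y_r)\ge d(x,y)/2$. Step 2 and \eqref{Rprop} give $g(x,y)\approx R(z,z)\approx R(x,y)$. This proves \eqref{green}.

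\smallskip
\noindent$\bullet$ \textit{Step 4. The three point inequality.} By symmetry we may assume $d(x,w)\ge d(x,y)/2$. Then \eqref{dk} gives
$$(x|w)\le(x|y)+C,\qquad k(x,w)\ge c\min\{1,k(x,y)\}.$$
Hence $R(x,w)\le CR(x,y)$ and $\Phi(k(x,w))\le C(1+\Phi(k(x,y)))$. If $\Phi(k(x,w))\ne0$, then also $\omega(x)\le CR(x,w)$. By \eqref{green}, $g(x,w)\le Cg(x,y)$. \hfill$\square$

\section{The diffusion equation}\label{sec5}

\subsection{The transformed semigroup}

Let $p^o_t$ be the heat kernel of $L+q$. By the Trotter formula, $e^{-t/\delta(o)^2}p_t\le p^o_t\le p_t$. So $T^*$ may equally be defined with
$$\tilde p_t(x,y):=\frac{p^o_t(x,y)}{h(x)h(y)}.$$
Let $P_t$ and $\G$ be the integral operators with kernels $\tilde p_t$ and $g$ with respect to $\nu$. Then $\{P_t\}$ is a symmetric semigroup on $L^2(\nu)$, and $\G=\int_0^\infty P_t\,dt$. We have $e^{-t(L+q)}h=\int_t^\infty e^{-s(L+q)}q\,ds$ and $q\le Mh$. Therefore
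\begin{equation}\label{mass}
e^{-Mt}\le P_t1\le1.
\end{equation}
In particular, two-sided bounds for $\tilde p_t$ persist at all later times.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $T^*<\infty$, then $\nu(\Omega)<\infty$.
\item[(b)] If $\nu(\Omega)<\infty$ and $\tilde p_t$ is bounded, then $T^*\le3t$.
\item[(c)] $L$ is intrinsically ultracontractive if and only if $T^*=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $P_t1\le1$. For (b) we argue as in \cite{DS}. By \eqref{mass}, there is a compact $K\subseteq\Omega$ with $\inf P_t\chi_K>0$. Then
$$\tilde p_{3t}(x,y)\ge P_t\chi_K(x)\,P_t\chi_K(y)\min_{K\times K}\tilde p_t$$
is bounded away from zero.

For (c), suppose $T^*=0$. Then $e^{-tL}$ is Hilbert--Schmidt by (a), so $L$ has a positive eigenfunction $e_1$, with eigenvalue $\lambda_1$. The identity $e_1=e^{\lambda_1t}e^{-tL}e_1$ shows that $M^{-1}h\le e_1\le Mh$. Conversely, let $L$ be intrinsically ultracontractive. Then $h\ge e^{-t(L+q)}h\ge M^{-1}e_1$, and $e_1\ge G((\lambda_1+q)e_1)\ge M^{-1}h$. In both cases $h$ and $e_1$ are interchangeable, which proves (c).
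\end{proof}

\subsection{Potentials of small sets}

Let $Z$ now be a maximal subset of $\Omega$ that is $1$-separated for $k$. We use the thinner shadows
$$S'(z):=\{x:(x|z)\ge k(z)-\kappa-1\}.$$
Note that $D_z\subseteq S'(z)\subseteq S(z)\subseteq\{k\ge k(z)-3\kappa-1\}$.

\begin{lemma}\label{shadows}
\begin{enumerate}
\item[(a)] $R(x,y)\approx\omega(o)+\int_0^{k(x)}\omega(\gamma_x(s))\,\chi_{S(\gamma_x(s))}(y)\,ds$.
\item[(b)] If $z\in\Omega$ and $x,y\in S(z)$, then $R(x,y)\ge c\,\omega(z)$. Moreover,
$$c\sum_{z\in Z}\omega(z)\chi_{S(z)}(x)\chi_{S(z)}(y)\le R(x,y)\le C\sum_{z\in Z}\omega(z)\chi_{S'(z)}(x)\chi_{S'(z)}(y).$$
\item[(c)] $Z$ is the union of at most $C$ classes with the following property. If $z,z'$ are in the same class, $k(z)\ge k(z')$, and $S'(z)$ meets $S'(z')$, then $S(z)\subseteq S(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{hyp}, $(y|\gamma_x(s))\ge s-\kappa$ for $s\le(x|y)$. Conversely, $y\in S(\gamma_x(s))$ forces $s\le(x|y)+4\kappa+1$. This proves (a).

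The function $z\mapsto(y|z)-k(z)$ is $1$-Lipschitz for $k$. Hence $x,y\in S'(z)$ whenever $z$ is within distance $1$ of $\gamma_x([0,(x|y)])$. This gives the upper bound in (b). If $x,y\in S(z)$, then $(x|y)\ge k(z)-4\kappa-1$. By \eqref{hyp}, the point $\gamma_x(\min\{k(z),(x|y)\})$ is then within distance $10\kappa+2$ of $z$. This gives both lower bounds in (b).

For (c), divide $Z$ into at most $C$ classes, in each of which distinct points are more than $7\kappa+3$ apart. Let $z\ne z'$ be as in the statement. By \eqref{hyp}, $(z|z')\ge k(z')-2\kappa-1$. Hence
$$k(z)-k(z')\ge k(z,z')-4\kappa-2>3\kappa+1.$$
Any $y\in S(z)$ thus has $(y|z)\ge k(z')$, and \eqref{hyp} gives $(y|z')\ge k(z')-3\kappa-1$.
\end{proof}

In the rest of this subsection $\nu(\Omega)<\infty$, so that $m(z)\to0$ as $k(z)\to\infty$. Let $\tau(s)$ be the supremum in \eqref{defT1}. By Lemma \ref{shadows}(a), for each $s$ there is $M_s<\infty$ such that, for every Borel set $U$,
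\begin{equation}\label{rowR}
\sup_x\int_UR(x,y)\,d\nu(y)\le M_s\,\nu(U)+C\tau(s).
\end{equation}
The same lemma gives $\tau(s)\le C\sup_x\int_{\{k\ge s-3\kappa-1\}}R(x,y)\,d\nu(y)$. Thus
\begin{equation}\label{T1alt}
T_1\approx\lim_{s\to\infty}\ \sup_x\int_{\{k>s\}}R(x,y)\,d\nu(y).
\end{equation}

Since $\delta(z)^2\approx\omega(z)\nu(D_z)\le\omega(z)m(z)$, the function $\delta$ is bounded when $T_1<\infty$. The first assertion of Lemma \ref{shadows}(b), together with the monotonicity of $t\log(1/t)$ near zero, also gives
\begin{equation}\label{onebox}
\limsup_{k(z)\to\infty}\ \delta(z)^2\log\frac1{\nu(D_z)}\le CT_2.
\end{equation}

\begin{lemma}\label{small}
Suppose that $\nu(\Omega)<\infty$ and $T_1+T_2<\theta<\infty$. Then $M_0:=\sup\G1$ is finite. Moreover, if $\nu(U)>0$ is sufficiently small, then
\begin{equation}\label{smallest}
\sup\G\chi_U\le C\theta\qquad\text{and}\qquad\|\G\|_{L^2(U,\nu)\to L^2(U,\nu)}\le\frac{C\theta}{\log(1/\nu(U))}.
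\end{equation}
\end{lemma}

\begin{proof}
Write $\eta:=\nu(U)$ and $\Theta:=\theta/\log(1/\eta)$. We treat the two terms of \eqref{green} separately.

H\"older's inequality gives, for every $U$,
\begin{equation}\label{loc}
\omega(x)\int_U\Phi(k(x,y))\,d\nu(y)\le C\delta(x)^2\min\{1,\eta/\nu(D_x)\}^{1/N}.
\end{equation}
With \eqref{rowR}, this shows that $M_0<\infty$. Now let $\eta$ be small. If $\nu(D_x)\le\eta^{1/2}$, then $k(x)$ is large, and \eqref{onebox} bounds \eqref{loc} by $C\Theta$. Otherwise \eqref{loc} is at most $M\eta^{1/(2N)}\le\Theta$. Together with \eqref{rowR}, this proves the first bound in \eqref{smallest}. By Schur's test, it also shows that the second term of \eqref{green} has norm at most $C\Theta$ on $L^2(U,\nu)$.

By Lemma \ref{shadows}(b), it remains to prove
\begin{equation}\label{embed}
\sum_{z\in Z}\omega(z)\Big(\int_{S'(z)}F\,d\nu\Big)^2\le C\Theta\int F^2d\nu
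\end{equation}
for $F\ge0$ vanishing outside $U$. If $m(z)>\eta^{1/2}$, the Cauchy--Schwarz inequality bounds the corresponding term by $\eta^{1/2}\omega(z)m(z)\int_{S(z)}F^2d\nu$. By Lemma \ref{shadows}(b), these terms add up to at most $C\eta^{1/2}M_0\int F^2d\nu$, which is acceptable for small $\eta$.

Let $Z'$ consist of the points with $m(z)\le\eta^{1/2}$ in one class of Lemma \ref{shadows}(c). For these points $k(z)$ is large, so \eqref{defT2} gives
\begin{equation}\label{test}
\int_{S(z)}\int_{S(z)}R\,d\nu\,d\nu\le2\Theta\,m(z),\qquad z\in Z'.
\end{equation}
Put $a_z:=m(z)^{-1}\int_{S'(z)}F\,d\nu$ and $Z_\lambda:=\{z\in Z':a_z>\lambda\}$. Go through $Z_\lambda$ in order of increasing $k(z)$, selecting a point whenever its thin shadow misses the thin shadows of the points already selected. The selected points $z_i$ have disjoint thin shadows, and each $z\in Z_\lambda$ has $S(z)\subseteq S(z_i)$ for some $i$. By Lemma \ref{shadows}(b) and \eqref{test},
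$$\sum_{z\in Z_\lambda}\omega(z)m(z)^2\le C\Theta\sum_im(z_i)\le\frac{C\Theta}{\lambda}\int_{\{F>\lambda/2\}}F\,d\nu.$$
The last step uses $\lambda m(z_i)\le2\int_{S'(z_i)\cap\{F>\lambda/2\}}F\,d\nu$. Multiplying by $2\lambda$ and integrating in $\lambda$ gives
$$\sum_{z\in Z'}\omega(z)m(z)^2a_z^2\le C\Theta\int F^2d\nu.$$
Summing over the classes proves \eqref{embed}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

By Lemma \ref{basic}(a) we may assume $\nu(\Omega)<\infty$.

\smallskip
\noindent$\bullet$ \textit{Step 1. The lower bound for $T^*$.} Suppose $\tilde p_t\le M$. Then $P_t$ is compact, so $L+q$ has discrete spectrum. Zero is not an eigenvalue, because $\E_o$ defines a norm. Hence $\sup\tilde p_s$ is bounded for $s\ge t$ and decays exponentially. After enlarging $M$ we have $\int_t^\infty\tilde p_s\,ds\le M$. Therefore $\G\chi_U\le t+M\nu(U)$ for every $U$. Since $R\le Cg$, \eqref{T1alt} gives $T_1\le Ct$.

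By the spectral theorem, the function
$$\phi(s):=\frac1{\nu(U)}\int_UP_s\chi_U\,d\nu$$
is log-convex. As $\phi(0)=1$ and $\phi(t)\le M\nu(U)$, we get $\phi(s)\le(M\nu(U))^{s/t}$ for $s\le t$. If $M\nu(U)<1$, it follows that
$$\frac1{\nu(U)}\int_U\int_Ug\,d\nu\,d\nu=\int_0^\infty\phi(s)\,ds\le\frac{t}{\log(1/(M\nu(U)))}+M\nu(U).$$
Taking $U=S(z)$ gives $T_2\le Ct$. Thus $T_1+T_2\le CT^*$.

\smallskip
\noindent$\bullet$ \textit{Step 2. Decay of potentials.} Let $T_1+T_2<\theta<\infty$. We claim that for some $t\le C\theta$ and all Borel sets $E$,
\begin{equation}\label{claim}
\sup P_t\G\chi_E\le M\nu(E)^{1/2}.
\end{equation}
Since $\G1\le M_0$, we may assume that $\eta:=\nu(E)^{1/2}$ is positive and small. Put
$$v:=\G\chi_E,\qquad U:=\{v>\eta\},\qquad u(t):=(P_tv-\eta)^+.$$
By symmetry $\int v\,d\nu\le M_0\eta^2$, so $\nu(U)\le M_0\eta$. If $\nu(U)=0$, then $P_tv\le\eta$ and there is nothing to prove.

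The function $P_tv$ decreases in $t$. So $u(t)$ decreases, is at most $M_0$, and vanishes outside $U$. Since $P_s1\le1$, we also have $u(t+s)\le P_su(t)$. Define
$$W_0:=u(0),\qquad W_j:=\int_0^\infty\frac{s^{j-1}}{(j-1)!}\,u(s)\,ds\quad(j\ge1).$$
Then $W_1\le\G W_0$, and for $j\ge1$,
$$W_{j+1}=\int_0^\infty\frac{s^{j-1}}{(j-1)!}\int_0^\infty u(s+\sigma)\,d\sigma\,ds\le\G W_j.$$
Let $\G_U$ be the operator with kernel $g$ on $(U,\nu)$. All the $W_j$ vanish outside $U$, and $u$ decreases. Hence, on $U$,
\begin{equation}\label{moments}
\frac{t^j}{j!}\,u(t)\le W_j\le M_0\,\G_U^j1,\qquad j\ge0.
\end{equation}

Choose $\lambda>0$ so that $\lambda\G_U$ has norm $1/2$ on $L^2(U,\nu)$. By Theorem \ref{T1}, its kernel satisfies the hypothesis of Lemma \ref{fnv} with a structural $Q$. Multiply \eqref{moments} by $\lambda^j$ and sum over $j$. By \eqref{fnv2} and \eqref{smallest},
$$e^{\lambda t}u(t)\le M_0e^{C_3\lambda\theta},\qquad\lambda\ge\frac{\log(1/\nu(U))}{C_3\theta},$$
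with $C_3$ structural. For $t:=2C_3\theta$ we obtain $u(t)\le M_0\nu(U)\le M_0^2\eta$. This proves \eqref{claim}.

\smallskip
\noindent$\bullet$ \textit{Step 3. The upper bound for $T^*$.} By \eqref{claim} and the finiteness of $\nu$,
$$|P_t\G F|\le M\int_0^\infty\nu(|F|>s)^{1/2}ds\le M\|F\|_{L^4(\nu)}.$$
So the symmetric operator $P_t\G$ maps $L^4$ to $L^\infty$, and by duality $L^1$ to $L^{4/3}$. By the Riesz--Thorin theorem it maps $L^2$ to $L^4$. Write $P_s=e^{-s\tilde L}$, so that $\G=\tilde L^{-1}$. Then
$$P_{3t}=(P_t\G)^2\,\tilde L^2P_t$$
maps $L^2$ to $L^\infty$, since $\tilde L^2P_t$ is bounded on $L^2$. Hence $\tilde p_{6t}$ is bounded, and $T^*\le18t\le C\theta$ by Lemma \ref{basic}(b). Letting $\theta$ decrease to $T_1+T_2$ completes the proof of \eqref{main}.

\smallskip
\noindent$\bullet$ \textit{Step 4. Continuity.} Suppose $T_1=T_2=0$. If $F$ is bounded with compact support in $\Omega$, then $\G F=G(hF)/h$ is bounded and continuous on $\Omega$, and $G(hF)$ is a solution in $\{\rho<r_0\}$ for some $r_0>0$. By iteration of \eqref{osc}, the oscillation of $\G F$ on $B(x,r)$ tends to zero with $r$, uniformly over the points with $\rho(x)\le r$. The sets $\{\rho\ge r\}$ are compact, so $\G F$ is uniformly continuous for $d$. By \eqref{smallest}, $\sup\G\chi_{\{k>s\}}\to0$ as $s\to\infty$. Hence $\G$ maps all bounded Borel functions into $C(X)$.

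Let $\{e_j\}$ be an orthonormal basis of eigenfunctions of $L$, with eigenvalues $\lambda_j$. For every $t>0$ we have $\sum_je^{-\lambda_jt}<\infty$ and $|e_j|\le M_te^{\lambda_jt}h$. So $e_j/h=\G((\lambda_j+q)e_j/h)\in C(X)$. The series
$$\frac{p_t(x,y)}{h(x)h(y)}=\sum_je^{-\lambda_jt}\,\frac{e_j(x)}{h(x)}\,\frac{e_j(y)}{h(y)}$$
converges uniformly on $[t_0,\infty)\times X\times X$ for each $t_0>0$. This completes the proof. \hfill$\square$

\subsection{Proof of Theorem \ref{T3}}

In case (a) the constant $1$ belongs to $\V$, so $h=1$. The assertion follows from Theorem \ref{T2} and Lemma \ref{basic}(b).

For the other parts we note that $h(z)\ge ce^{-Ck(z)}$ and $\delta(z)\ge e^{-k(z)}\delta(o)$. Hence
\begin{equation}\label{logm}
\log(1/m(z))\le\log(1/\nu(D_z))\le Ck(z)+M.
\end{equation}

\smallskip
\noindent$\bullet$ \textit{Part (b).} Write $x=\varphi(\xi)$ and $y=\varphi(w)$. By Koebe's theorem, $k$ is comparable to the hyperbolic metric, and $k(y)\approx\log\frac{1+|w|}{1-|w|}$. By the Schwarz lemma and Koebe's theorem, $\varphi^{-1}(D_o)$ lies between the discs $\{|w|<c\}$ and $\{|w|\le1/2\}$, and $q\,dy$ pulls back to a measure with bounded density. The Dirichlet Green function of $\Omega$ is
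$$G^D(x,y)=\frac1{2\pi}\log\Big|\frac{1-\bar\xi w}{\xi-w}\Big|.$$
We have $h\le G^Dq\le C(1-|w|)$. Also $h$ is positive and superharmonic, with $h\ge c$ on $D_o$. The minimum principle gives $h(y)\approx1-|w|$.

By the resolvent identity,
$$G(x,y)\le G^D(x,y)\le G(x,y)+\int G^D(x,z)q(z)G^D(z,y)\,dz\le G(x,y)+Ch(x)h(y).$$
Since $g\ge c\,\omega(o)\ge c$, we conclude that $G\approx G^D$. For $k(x,y)\ge1$, Theorem \ref{T1} then gives $R(x,y)\approx|1-\bar\xi w|^{-2}$. This extends to all $x,y$, because both sides change by a bounded factor when $y$ moves a bounded $k$-distance.

The measure $\nu$ corresponds, up to a constant factor, to $(1-|w|)^2|\varphi'(w)|^2dw$. If $\nu(\Omega)=\infty$, then $T^*=I_1=\infty$. Otherwise \eqref{T1alt} gives $T_1\approx I_1$. Here we use Fatou's lemma in one direction, and in the other the inequality $|\zeta-w|\le2|1-\bar\xi w|$ for $\xi\in[0,\zeta)$.

It remains to show that $T_2\approx I_2$ when $T_1<\infty$. In that case $\delta$ is bounded, so $\log(1/\nu(D_y))\ge ck(y)-M$. By \eqref{onebox}, $I_2\le CT_2$.

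Conversely, Hardy's inequality $\int u^2\delta^{-2}\le16\int|\nabla u|^2$ holds for $u\in H^1_0(\Omega)$ on every simply connected proper planar domain \cite{Anc86}. By duality, $\int fGf\le16\int\delta^2f^2$ for $f\ge0$. Taking $f=h\chi_{S(z)}$, we get
$$\frac1{m(z)}\int_{S(z)}\int_{S(z)}R\,d\nu\,d\nu\le C\sup_{S(z)}\delta^2\le C\,\frac{I_2+o(1)}{k(z)}\qquad\text{as }k(z)\to\infty.$$
With \eqref{logm}, this gives $T_2\le CI_2$. Finally, if the area $\int_{\mathbb D}|\varphi'|^2$ is finite, then $I_1=0$, because $1-|w|\le|\zeta-w|$.

\smallskip
\noindent$\bullet$ \textit{Part (c).} Here $\nu(\Omega)\le|\Omega|<\infty$, and $V(s):=|\{k\ge s-3\kappa-1\}|$ is $o(s^{-2})$. Since $S(z)\subseteq B(z,C\rho(z))$ and $N=2$, \eqref{carl} gives $\omega(z)\,\nu(U\cap S(z))\le C|U\cap S(z)|$ for every $U$. By Lemma \ref{shadows}(a),
$$\sup_x\int_{\{k\ge s\}}R(x,y)\,d\nu(y)\le CV(s)+C\int_0^\infty\min\{V(s),V(\sigma)\}\,d\sigma=o(1/s).$$
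Thus $T_1=0$ by \eqref{T1alt}, and $T_2=0$ by \eqref{logm}. Theorem \ref{T2} concludes the proof. \hfill$\square$

\end{document}
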